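\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Lie}{{\mathcal L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Integrals of eigenfunctions and failure of QUE]
{Integrals of eigenfunctions over hypersurfaces and the failure of quantum unique ergodicity in nonpositive curvature}
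\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed real-analytic Riemannian $3$-manifold whose sectional curvatures are strictly negative away from a single closed geodesic, together with explicit $L^2$-normalized Laplace eigenfunctions $e_j$ and a closed embedded surface $H$, such that
\[
\int_H e_j \, d\sigma_H \quad \text{is a nonzero constant independent of } j.
\]
The geodesic flow is ergodic, but all the microlocal mass of the $e_j$ lies on a Lagrangian submanifold, so quantum unique ergodicity fails. Allowing finitely many exceptional geodesics, we find such a metric on every closed orientable fibered hyperbolic $3$-manifold. We obtain the same eigenfunctions for a complete finite-volume metric of everywhere negative curvature on the figure-eight knot complement.

Earlier examples in nonpositive curvature rely on flat or product regions. Ours contain no flat strip. We start from the singular solvable metric of a pseudo-Anosov mapping torus and make its curvature nonpositive while keeping the fibration harmonic with gradient of constant length.
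\end{abstract}

\maketitle

\section{Statement of results}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n$, and let $e_\lambda$ satisfy $-\Delta_g e_\lambda=\lambda^2e_\lambda$ and $\|e_\lambda\|_{L^2(M)}=1$. For a hypersurface $H\subset M$ and $b\in C_0^\infty(H)$, Zelditch \cite{Zel} proved
\begin{equation}\label{standard}
\int_H b\, e_\lambda\, d\sigma_H=O(1),
\end{equation}
extending work of Good \cite{Good} and Hejhal \cite{Hejhal} on hyperbolic surfaces. This is sharp on spheres and on flat tori, and one would like to know how much negative curvature is needed to improve it.

Chen and Sogge \cite{CS} replaced $O(1)$ by $o(1)$ for geodesics in negatively curved surfaces. Sogge, Xi and Zhang \cite{SXZ} obtained $O((\log\lambda)^{-1/2})$, and they allowed the curvature to vanish to finite order. On any nonpositively curved surface, Wyman \cite{W1,W2} proved decay for curves whose geodesic curvature avoids that of the tangent horocycles. In higher dimensions he proved the logarithmic bound in nonpositive curvature provided that
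\begin{equation}\label{rank}
\rank(U-U^+)+\rank(U-U^-)\geq n
\end{equation}
along $H$ \cite{W3}. Here $U$ and $U^\pm$ are the shape operators of $H$ and of the two tangent horospheres, with respect to one unit normal. Canzani and Galkowski \cite{CG1,CG2} showed that no hypothesis on $H$ is needed for the logarithmic bound on a surface with Anosov geodesic flow, or for the bound $o(1)$ in constant negative curvature. They conjectured that none is needed whenever the geodesic flow is Anosov.

In nonpositive curvature the familiar obstructions to decay are flat: a torus, or more generally a product with a circle. The situation is similar for the closely related quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS}. In its phase space form (see \cite{Non}) it asserts that on a closed negatively curved manifold, $\langle Ae_\lambda,e_\lambda\rangle$ tends to the Liouville average of the principal symbol of $A$ for every pseudodifferential operator $A$ of order zero. Donnelly \cite{Don} found nonpositively curved manifolds with ergodic geodesic flow on which quasimodes concentrate in a flat cylinder. Hassell and Hillairet \cite[Appendix]{Has} showed that QUE fails on such surfaces for almost every length of the cylinder.

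It is natural to ask whether flat regions are the only obstruction, both to the decay of \eqref{standard} and to QUE. We show that they are not. In dimension three, both can fail when the curvature vanishes along just one closed geodesic.

\medskip
\noindent\textbf{Notation.} We write $K(\Pi)$ for the sectional curvature of a tangent plane $\Pi$, and $\Lie_X$ for the Lie derivative along $X$. A map $t:M\to\R/\Z$ lifts locally to a real function, so $dt$, $\nabla t$ and $\Delta_g t$ are globally defined. The letters $c$ and $C$ denote positive constants which may change from line to line.

\begin{theorem}\label{main}
Let $M$ be a closed orientable hyperbolic $3$-manifold which fibers over the circle. Then $M$ carries a real-analytic Riemannian metric $g$, a real-analytic fibration $t:M\to\R/\Z$, and a finite union $Z$ of closed geodesics with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
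\item $K(\Pi)\leq 0$ for all $\Pi$, and $K(\Pi)=0$ only if $\Pi$ contains a tangent line of $Z$.
\item $|dt|_g=1$ and $\Delta_g t=0$.
\end{enumerate}
There are $M$ for which $Z$ is a single closed geodesic.
\end{theorem}

By Agol's theorem \cite{Agol}, every closed hyperbolic $3$-manifold has a finite cover to which Theorem \ref{main} applies. Property (ii) says that the functions
\begin{equation}\label{ej}
e_j=\Big(\frac{2}{\vol M}\Big)^{1/2}\cos(2\pi j t),\qquad j=1,2,\ldots,
\end{equation}
are normalized eigenfunctions with $\lambda=2\pi j$. Define a probability measure $\mu$ on $S^*M$ by
\[
\int F\,d\mu=\frac1{2\vol M}\int_M\big(F(x,dt)+F(x,-dt)\big)\,dV(x).
\]
It is supported on a $3$-dimensional Lagrangian submanifold of $T^*M$ contained in the $5$-dimensional manifold $S^*M$.

\begin{corollary}\label{cor}
Let $(M,g)$ be as in Theorem \ref{main}, and let $H=\{t=0\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
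\item The bound \eqref{standard} is saturated. For all $j$ and all $b\in C^\infty(H)$,
\[
\int_H b\,e_j\,d\sigma_H=\Big(\frac{2}{\vol M}\Big)^{1/2}\int_H b\,d\sigma_H.
\]
\item The geodesic flow is ergodic for Liouville measure, but QUE fails. For every classical pseudodifferential operator $A$ of order zero, with principal symbol $\sigma_A$,
\begin{equation}\label{limit}
\lim_{j\to\infty}\langle Ae_j,e_j\rangle=\int\sigma_A\,d\mu.
\end{equation}
\item The entropy of $\mu$ is positive. It equals one half of the $\mu$-average of the sum of the positive Lyapunov exponents of the geodesic flow.
\item The metric $g$ is a $C^\infty$ limit of metrics of strictly negative curvature.
\end{enumerate}
\end{corollary}

Thus $g$ lies on the boundary of the set of metrics covered by the conjectures of Rudnick--Sarnak and Canzani--Galkowski, and the conclusions of both are false for $g$. Part (c) says that $\mu$ attains the half-entropy lower bound conjectured for Anosov flows by Anantharaman and Nonnenmacher \cite{AN}, and proved for nonpositively curved surfaces by Rivi\`ere \cite{Riv}. The closest analogue we know is in a toy model: Kelmer \cite{Kel} found eigenstates of quantized toral automorphisms which concentrate on invariant submanifolds. We will also see that the left side of \eqref{rank} equals $n-1$ almost everywhere on $H$, so Wyman's condition fails by the smallest possible amount.

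If we give up compactness, the exceptional geodesics can be moved to infinity.

\begin{theorem}\label{cusped}
The figure-eight knot complement $M$ carries a complete smooth metric $g$ of finite volume with
\[
-C\leq K(\Pi)<0\qquad\text{for all }\Pi,
\]
and a fibration $t:M\to\R/\Z$ with $|dt|_g=1$ and $\Delta_gt=0$. The functions \eqref{ej} are $L^2$ eigenfunctions. They satisfy Corollary \ref{cor}\textup{(a)} and \eqref{limit} whenever $b$ and the kernel of $A$ have compact support.
\end{theorem}

The proof applies to the mapping torus of any pseudo-Anosov map of a punctured surface.

We point out two limitations. Neither theorem contradicts the two conjectures above. In Theorem \ref{main} the set $Z$ cannot be empty (Remark \ref{necessary}), and in Theorem \ref{cusped} the supremum of the curvature is zero. Also, as in the bouncing ball examples, the failure of QUE is detected by the momentum variable. The densities $e_j^2\,dV$ do equidistribute on $M$.

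We now describe the proof. It is classical that eigenfunctions pull back under Riemannian submersions with minimal fibers \cite{BB}. In particular, \eqref{ej} are eigenfunctions on compact quotients of Sol \cite{BDV}, where the curvature takes both signs. Our starting point is the singular Sol metric which Cannon and Thurston \cite{CT} attach to a pseudo-Anosov map. It satisfies (ii), but it has cone singularities along finitely many closed orbits of $\nabla t$, and positive curvature tangent to the fibers. We first encode metrics satisfying (ii) by closed $2$-forms, and show that after shrinking the fibers, negativity of the curvature reduces to two inequalities. We then smooth the cones so that these inequalities hold weakly. This slows the flow near the singular orbits, as in the smooth models of Gerber and Katok \cite{GK}, and it is related to the cone smoothing of Gromov and Thurston \cite{GT} and the cusps of Fujiwara \cite{Fuj}. The new difficulty is to keep the flow lines geodesic and the fibers minimal. Finally, we spread a little of the negative curvature of the cones over the rest of each fiber.

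\section{Reduction and passage to the mapping torus}

We first deduce the spectral statements from the geometric ones. We then reduce the geometric statements to Propositions \ref{local} and \ref{global} below. The following observation will be used twice.

\begin{lemma}\label{compact}
Let $D_0$ and $D_1$ be continuous functions on a compact space, with $D_0\geq0$ everywhere and $D_1>0$ where $D_0=0$. If $D_\delta=D_0+\delta D_1+O(\delta^2)$ uniformly, then $\inf D_\delta>0$ for all small $\delta>0$.
\end{lemma}

\begin{proof}
We have $D_1\geq c$ on an open neighborhood of $\{D_0=0\}$, and $D_0\geq c$ on its complement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By (ii), $\Delta_g(F\circ t)=F''\circ t$ for any smooth $F$ on $\R/\Z$. The unit vector field $X=\nabla t$ is divergence free and its flow translates $t$. Hence $t$ pushes the volume forward to a multiple of Lebesgue measure. So the $e_j$ are normalized eigenfunctions, and (a) is immediate.

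For (b), we have
\[
A(e^{\pm2\pi ijt})=\sigma_A(x,\pm dt)\,e^{\pm2\pi ijt}+O(j^{-1})
\]
by stationary phase. The cross terms in $\langle Ae_j,e_j\rangle$ tend to zero after an integration by parts along $X$, and \eqref{limit} follows. A geodesic with a nonzero perpendicular parallel Jacobi field is tangent to a plane of zero curvature at each of its points, so by (i) it lies in $Z$. Thus every unit vector not tangent to $Z$ has rank one. On a closed nonpositively curved manifold of rank one, the geodesic flow is ergodic on the set of rank one vectors \cite{Pes,BaBr,Bur}. Here this set has full measure.

For (c), the integral curves of $X$ are geodesics because $|dt|=1$. So the graph of $X$ is invariant, and the geodesic flow on it is the flow of $X$ on $M$. That flow preserves volume, so its Lyapunov exponents are $\chi,0,-\chi$ for some measurable $\chi\geq0$. By Pesin's formula, its entropy is the average of $\chi$. The Jacobi fields $J\perp X$ with $J'=\nabla_JX$ form an invariant Lagrangian subspace of the perpendicular Jacobi fields, and the quotient by this subspace is dual to it. Therefore the exponents of the geodesic flow at $X(x)$ are $\chi,\chi,0,-\chi,-\chi$. The same applies to $-X$.

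It remains to see that $\chi>0$ almost everywhere. The perpendicular Jacobi fields which are bounded in the past form a $2$-dimensional space, and they satisfy $J'=U^+J$ with $U^+\geq0$. Suppose such a field has $J(0)\neq0$ and $J'(0)=0$. Since $|J|^2$ is convex and bounded in the past, it is constant in the past. The Jacobi equation then shows that $J(0)$ and $X$ span a plane of zero curvature. Hence $U^+$ is positive definite off $Z$. Now $(\log|J|)'$ is at least the smaller eigenvalue of $U^+$, and the time average of this eigenvalue is positive almost everywhere by Birkhoff's theorem. So two exponents are positive, which gives $\chi>0$.

For (d), take $\psi\in C^\infty(M)$ equal to $d(\cdot,Z)^2$ near $Z$. The curvature $K_\delta$ of $e^{2\delta\psi}g$ satisfies
\[
-e^{2\delta\psi}K_\delta(\Pi)=-K(\Pi)+\delta\tr(\Hess\psi|_\Pi)+O(\delta^2).
\]
The trace equals $2$ on every plane containing a tangent line of $Z$. Now apply Lemma \ref{compact}.
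\end{proof}

\begin{remark}
Let $U=\nabla X$ be the shape operator of the fibers. At almost every point, one solution of $J'=UJ$ decays in the past and another decays in the future. So $U-U^+$ and $U-U^-$ both have a kernel. Since $U^+-U^-$ is positive definite off $Z$, each has rank exactly one, as claimed after Corollary \ref{cor}.
\end{remark}

The arguments for (a) and \eqref{limit} apply equally in the setting of Theorem \ref{cusped}. There $e_j$ and $\Delta_ge_j$ are bounded, hence square integrable, and $e_j$ lies in the domain of the Laplacian because $g$ is complete.

We turn to the construction. Let $F$ be a closed oriented surface and let $\Sigma\subset F$ be finite and nonempty. Suppose $F\setminus\Sigma$ has charts $x+iy$ with transition maps of the form $w\mapsto\pm w+\text{const}$, and that each point of $\Sigma$ is a cone point of the resulting flat metric, of angle $p\pi$ for some integer $p\geq1$. The integer $p$ may depend on the point. Let $\Phi$ be a homeomorphism of $F$ which preserves $\Sigma$ and is given in these charts by
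\[
(x,y)\mapsto\pm(e^{\Lambda}x,e^{-\Lambda}y)+\text{const},\qquad\Lambda>0.
\]
Let $\overline M$ be the quotient of $F\times\R$ by $(\xi,t)\sim(\Phi\xi,t-1)$, and let $Z$ be the image of $\Sigma\times\R$. We treat two cases together.

In the \emph{closed case}, all $p\geq3$ and $M=\overline M$. By Thurston's classification \cite{Th,FM}, the monodromy of a closed orientable fibered hyperbolic $3$-manifold is isotopic to such a $\Phi$. Conversely, each such $\overline M$ is hyperbolic, again by Thurston. Since homeomorphic $3$-manifolds are diffeomorphic, it suffices to prove Theorem \ref{main} for these $\overline M$. For an example with connected $Z$, glue opposite sides of an L-shaped region made of three unit squares. The result has genus two and a single cone point, of angle $6\pi$. It has affine automorphisms with derivatives
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
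$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
Their composition has derivative $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$, and has the required form after a rotation of the charts.

In the \emph{punctured case}, $p\geq1$ is arbitrary and $M=\overline M\setminus Z$. The figure-eight knot complement arises from $F=\R^2/\Z^2$, $\Sigma=\{0\}$, $p=2$ and $\Phi=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

Away from $Z$ we use the charts $(w,t)$, where
\[
w=e^{\Lambda t}x+ie^{-\Lambda t}y.
\]
Near a component of $Z$ we normalize $w$ to vanish on $Z$ and use the chart $(z,t)$, where
\begin{equation}\label{z}
z^p=w^2.
\end{equation}
Going once around the component multiplies $z$ by a $p$-th root of unity. All transition maps are real-analytic, and holomorphic on each fiber of $t$. So $\overline M$ is a real-analytic manifold, $t$ is an analytic fibration, and the fibers carry complex structures depending analytically on the point. These structures are fixed from now on.

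\begin{deff}\label{admissible}
A smooth $2$-form $\beta$ on $M$ is \emph{admissible} if it is closed and restricts to a positive area form on each fiber. Given such a form, let $X$ be the vector field with $\iota_X\beta=0$ and $dt(X)=1$. Let $h$ be the conformal metric on the fibers whose area form is $\beta$, extended to $TM$ by $h(X,\cdot)=0$. For $\epsilon>0$ put
\[
g_\epsilon=dt^2+\epsilon^2h.
\]
\end{deff}

For this metric $X=\nabla t$ is a unit vector field, and the volume form is $\epsilon^2dt\wedge\beta$. Cartan's formula gives $\Lie_Xdt=0$ and $\Lie_X\beta=0$, so $X$ is divergence free. Hence
\begin{equation}\label{automatic}
|dt|_{g_\epsilon}=1\quad\text{and}\quad\Delta_{g_\epsilon}t=0\qquad\text{for every admissible }\beta\text{ and every }\epsilon.
\end{equation}
Only the curvature remains to be arranged.

The flow of $X$ maps fibers to fibers, so $\Lie_X$ acts on tensors along the fibers. Let $\nabla^h$ be the Levi-Civita connection of the fibers, and let $Y_1,Y_2$ be a positive $h$-orthonormal frame. Let $-k$ be the Gaussian curvature of $h$, and define
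\begin{equation}\label{tensors}
U=\tfrac12h^{-1}\Lie_Xh,\qquad S=\Lie_XU+U^2,\qquad B=(\nabla^h_{Y_1}U)Y_2-(\nabla^h_{Y_2}U)Y_1.
\end{equation}
The endomorphisms $U$ and $S$ are symmetric, and $\tr U=0$. The quantities $U$, $S$, $B$ and $k$ are independent of $\epsilon$ and are smooth functions of the $2$-jet of $\beta$. Where $S$ is positive definite, we set
\begin{equation}\label{D}
D=k-h(S^{-1}B,B).
\end{equation}

The singular Sol metric corresponds to $\beta_0=dx\wedge dy$ on $\overline M\setminus Z$. For this form, $X=\partial_t$ in the coordinates $(x,y,t)$ and $h=e^{2\Lambda t}dx^2+e^{-2\Lambda t}dy^2$. Thus
\begin{equation}\label{sol}
U=\operatorname{diag}(\Lambda,-\Lambda),\qquad S=\Lambda^2I,\qquad B=0,\qquad k=D=0.
\end{equation}
We will modify $\beta_0$ first near $Z$ and then everywhere else.

\begin{proposition}\label{local}
There are an open tubular neighborhood $\T$ of $Z$ and an admissible form $\beta_1$, equal to $\beta_0$ outside $\T$, with the following properties.
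\begin{enumerate}[label=\textup{(\arabic*)}]
\item $U$, $S$, $B$ and $k$ are bounded with respect to $h$. On $\T\setminus Z$ we have $S>0$ and $D>0$, and $D\geq c$ in a punctured neighborhood of $Z$.
\item In the closed case, $\beta_1$ is real-analytic near $Z$, and $S\geq c|z|^{2p-4}$ there. On $Z$, the field $X$ is tangent to $Z$, the tensors $U$, $S$, $B$ vanish, and $k>0$.
\item In the punctured case, $g_\epsilon$ is complete and has finite volume.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{global}
There is an admissible form $\beta_2$, equal to $\beta_1$ near $Z$, such that
\begin{equation}\label{strict}
S>0\ \text{ on }M\setminus Z\qquad\text{and}\qquad\inf_{M\setminus Z}D>0.
\end{equation}
In the closed case there is also a real-analytic admissible form $\beta_3$ which satisfies \eqref{strict} and has the same $2$-jet as $\beta_1$ at each point of $Z$.
\end{proposition}

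\section{Sectional curvature bounds}

In this section we explain the role of $S$ and $D$, and deduce the two theorems from the propositions. Let $R$ be the curvature tensor of $g_\epsilon$, and let $\mathcal R$ be the symmetric form on bivectors given by
\[
\mathcal R(v_1\wedge v_2,v_3\wedge v_4)=g_\epsilon(R(v_1,v_2)v_4,v_3).
\]
If $\Omega$ is a unit bivector representing $\Pi$, then $K(\Pi)=\mathcal R(\Omega,\Omega)$. Every bivector can be written as
\[
\Omega=s\,\epsilon^{-2}\,Y_1\wedge Y_2+\epsilon^{-1}\,Y\wedge X,
\]
with $s\in\R$ and $Y$ tangent to the fiber. Its squared norm is $s^2+h(Y,Y)$, and the corresponding plane contains $X$ exactly when $s=0$.

\begin{lemma}\label{curvature}
For every admissible $\beta$,
\begin{equation}\label{form}
-\mathcal R(\Omega,\Omega)=h(SY,Y)-2s\,\epsilon^{-1}h(B,Y)+s^2(\epsilon^{-2}k+\det U).
\end{equation}
In particular, all sectional curvatures are negative at any point where $S>0$ and $D+\epsilon^2\det U>0$.
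\end{lemma}

\begin{proof}
Let $\nabla$ be the connection of $g_\epsilon$. Since $X$ is a unit gradient field, $\nabla_XX=0$ and $\nabla_YX=UY$ for $Y$ tangent to the fibers. Hence
\[
(\Lie_XU)Y=[X,UY]-U[X,Y]=(\nabla_XU)Y.
\]
The Riccati equation therefore reads $R(Y,X)X=-SY$. The fibers have Gaussian curvature $-\epsilon^{-2}k$ and connection $\nabla^h$. So the Codazzi equation gives $R(Y_1,Y_2)X=B$, and the Gauss equation shows that the plane tangent to the fiber has sectional curvature $-\epsilon^{-2}k-\det U$. As $g_\epsilon=\epsilon^2h$ on the fibers, these three identities give \eqref{form}.

If $S>0$, put $Y'=Y-s\epsilon^{-1}S^{-1}B$ and complete the square:
\[
-\mathcal R(\Omega,\Omega)=h(SY',Y')+s^2\epsilon^{-2}(D+\epsilon^2\det U).
\]
The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{cusped}, given Propositions \ref{local} and \ref{global}]
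Use $\beta_3$ in the closed case and $\beta_2$ in the punctured case. In both cases $U$, $S$, $B$ and $k$ are bounded. By \eqref{strict} we may fix $\epsilon$ so small that $D+\epsilon^2\det U>0$ on $M\setminus Z$. Let $g=g_\epsilon$. By Lemma \ref{curvature}, its sectional curvatures are bounded, and negative on $M\setminus Z$. The conditions on $t$ hold by \eqref{automatic}.

In the punctured case, $\beta_2=\beta_1$ outside a compact set, so $g$ is complete and has finite volume. This proves Theorem \ref{cusped}.

In the closed case $g$ is real-analytic. The set $Z$ consists of closed orbits of $X$, which are geodesics. On $Z$, the right side of \eqref{form} is $s^2\epsilon^{-2}k$ with $k>0$. This is nonnegative, and vanishes only for planes containing $X$. This proves Theorem \ref{main}.
\end{proof}

\begin{remark}\label{necessary}
Some flat planes are unavoidable in the closed case. Suppose that $K\leq0$ and that $t$ satisfies (ii), with closed fibers of negative Euler characteristic. The trace-free symmetric tensor $U$ must vanish somewhere on each fiber, since otherwise its positive eigenspace would be a line field. At such a point $\tr S=\tr U^2=0$. But $S\geq0$ by the Riccati equation. So $S=0$ there, and every plane containing $X$ has zero curvature.
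\end{remark}

\section{Curvature near the singular orbits}

We now prove Proposition \ref{local}. We work near one component of $Z$, in the chart $(z,t)$, and write $z=e^{r+i\theta}$. Fix $r_0$ so that the sets $\{r<r_0+1\}$ are disjoint embedded tubes about the components of $Z$, and let $\T$ be the union of the tubes $\{r<r_0\}$.

By \eqref{z}, the flat metric $|dw|^2$ on the fibers is
\[
a_0(r)^2(dr^2+d\theta^2),\qquad a_0(r)=\frac p2\,e^{pr/2}.
\]
Along the flow lines of $\beta_0$ we have $dw/dt=\Lambda\bar w$. In our chart, the vector field of $\beta_0$ is therefore $\partial_t$ plus the gradient, for the flat metric, of the harmonic function
\[
f=\frac\Lambda2\Re w^2=\frac\Lambda2\Re z^p.
\]

We keep $f$ and change the metric within its conformal class. Let
\[
h_a=a(r)^2(dr^2+d\theta^2)
\]
be a metric on the $z$-disc with area form $\omega$. Let $V$ be the $h_a$-gradient of $f$, and set
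\begin{equation}\label{beta1}
\beta_1=\omega-dt\wedge\iota_V\omega.
\end{equation}
Harmonicity is conformally invariant in dimension two, so $d\iota_V\omega=0$ and $\beta_1$ is closed. It is admissible, with $X=\partial_t+V$ and with fiber metric $h_a$. It is invariant under multiplication of $z$ by $p$-th roots of unity, so it is well defined on the tube. Where $a=a_0$, it has the same kernel and the same restriction to the fibers as $\beta_0$, and so it equals $\beta_0$.

For forms of this type, our two inequalities reduce to a convexity condition.

\begin{lemma}\label{convex}
Let $E=\frac12|V|^2$, and let $W$ be the rotation of $V$ by $\pi/2$. Here norms and Hessians are taken with respect to $h_a$. For the form \eqref{beta1},
\begin{equation}\label{SB}
U=\Hess f,\qquad S=\Hess E+k\,W\otimes W,\qquad B=kW.
\end{equation}
If $\Hess E>0$ and $k\geq0$, then $S>0$ and
\begin{equation}\label{Dformula}
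D=\frac{k}{1+kq},\qquad\text{where }q=\langle(\Hess E)^{-1}W,W\rangle.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $\nabla$ and $R$ refer to $h_a$. Nothing depends on $t$, so $\Lie_X$ acts on the tensors in question as $\Lie_V$. Thus $U=\nabla V=\Hess f$, and
\[
\Lie_XU=\nabla_VU-[\nabla V,U]=\nabla_VU.
\]
Using the symmetry of $\nabla_YU$ and then the Ricci identity, we find
\begin{align*}
\Hess E(Y,Y)&=|UY|^2+\langle(\nabla_YU)V,Y\rangle\\
&=|UY|^2+\langle(\nabla_VU)Y,Y\rangle+\langle R(Y,V)V,Y\rangle\\
&=\langle SY,Y\rangle-k\langle W,Y\rangle^2.
\end{align*}
The Ricci identity also gives $B=R(Y_1,Y_2)V=kW$. This proves \eqref{SB}.

If $\Hess E>0$ and $k\geq0$, then $S>0$, and $S(\Hess E)^{-1}W=(1+kq)W$. Hence $\langle S^{-1}W,W\rangle=q/(1+kq)$, and
\[
D=k-\frac{k^2q}{1+kq}=\frac{k}{1+kq}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
We specify $a$ through its logarithmic derivative $m=a'/a$. Choose a smooth function $m:\R\to(0,p/2]$ such that
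\begin{equation}\label{m}
m=\frac p2\ \text{ for }r\geq r_0,\qquad 0<m'<\frac{p^2}4\ \text{ for }r<r_0,
\end{equation}
and such that, for all sufficiently negative $r$,
\[
m=1+e^{2r}\ \text{ in the closed case},\qquad m=-1/r\ \text{ in the punctured case}.
\]
This is possible because the limit of $m$ at $-\infty$, which is $1$ or $0$, is less than $p/2$. Let $a$ solve $a'=ma$ with $a=a_0$ for $r\geq r_0$. Define $\beta_1$ by \eqref{beta1} in each tube, and let $\beta_1=\beta_0$ outside $\T$.

We have
\[
k=\frac{m'}{a^2},\qquad E=\frac{\Lambda^2p^2}{8}\,\frac{e^{2pr}}{a^2},\qquad E'=2(p-m)E.
\]
The Hessian of a function of $r$ alone is $(E''-mE')\,dr^2+mE'\,d\theta^2$. So the eigenvalues of $\Hess E$ with respect to $h_a$ are $2Ea^{-2}\nu_1$ and $2Ea^{-2}\nu_2$, where
\begin{equation}\label{nu}
\nu_1=(p-m)(2p-3m)-m',\qquad\nu_2=m(p-m).
\end{equation}
Since $0<m\leq p/2$, we have $(p-m)(2p-3m)\geq p^2/4$. Hence $\nu_1$ and $\nu_2$ are positive by \eqref{m}. Also $k>0$ for $r<r_0$. Lemma \ref{convex} now gives $S>0$ and $D>0$ on $\T\setminus Z$. Since $|W|^2=2E$, we have moreover
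\begin{equation}\label{kq}
0\leq kq\leq\frac{m'}{\min(\nu_1,\nu_2)}.
\end{equation}

It remains to examine the limit $r\to-\infty$. In the closed case, $a=c_1|z|e^{|z|^2/2}$ near $z=0$ for some $c_1>0$, so
\[
h_a=c_1^2e^{|z|^2}|dz|^2.
\]
Thus $h_a$ and $\beta_1$ extend real-analytically across $Z$, where $k=2/c_1^2$. The functions $\nu_1$ and $\nu_2$ have positive limits and $m'\to0$. By \eqref{Dformula} and \eqref{kq}, $D\to2/c_1^2$. The factor $Ea^{-2}$ is comparable to $|z|^{2p-4}$, so $S\geq\Hess E\geq c|z|^{2p-4}$. As $p\geq3$, both $V$ and $\Hess f$ vanish at $z=0$. So on $Z$ we have $X=\partial_t$, and $U$, $S$, $B$ vanish. Boundedness follows from compactness of $M$.

In the punctured case, $a=c_1/|r|$ for very negative $r$. Thus $h_a$ is a complete cusp of finite area, with $k=1/c_1^2$. Here $m'=r^{-2}$, while $\nu_1\to2p^2$ and $|r|\nu_2\to p$. By \eqref{Dformula} and \eqref{kq}, $D\to1/c_1^2$. Both $E$ and $Ea^{-2}$ tend to zero, so $V$, $S$ and $B$ are bounded. The tensor $U$ is bounded because $\tr U^2=\tr S$. Finally, since $V$ is bounded, $g_\epsilon$ is uniformly equivalent in the cusp to the product metric $dt^2+\epsilon^2h_a$. So it is complete and has finite volume.
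\end{proof}

\section{Conclusion of the proof of Theorems \ref{main} and \ref{cusped}}

The form $\beta_1$ satisfies $S>0$ and $D\geq0$ on $M\setminus Z$, but $D$ vanishes outside $\T$ by \eqref{sol}. In that region the sectional curvature tangent to the fibers is still $\Lambda^2>0$, for every $\epsilon$. We correct this by a small perturbation. The key point is that it changes $k$ to first order, while $h(S^{-1}B,B)$ changes only to second order.

\begin{proof}[Proof of Proposition \ref{global}]
\emph{The smooth form.} Let $h_1$ and $X_1$ be the fiber metric and vector field of $\beta_1$, and let $\Delta_1$ be the Laplacian of $h_1$ on the fibers. We first find $u\in C^\infty(M)$ which vanishes near $Z$ and satisfies
\begin{equation}\label{biharmonic}
\Delta_1^2u=1\qquad\text{on }M\setminus\T.
\end{equation}
Let $\T'$ be the union of the smaller tubes $\{r<r_0-1\}$. Choose a smooth metric $\hat h$ on the closed fibers of $\overline M$ which equals $h_1$ outside $\T'$. Each fiber meets $\T'$ in a nonempty open set. So there is $v\in C^\infty(\overline M)$ which equals $1$ outside $\T'$ and has $\hat h$-mean zero on each fiber. On each fiber, let $\hat u$ be the solution of $\Delta_{\hat h}^2\hat u=v$ with mean zero. The operators $\Delta_{\hat h}$ form a smooth elliptic family whose kernels are the constants, so $\hat u$ is smooth on $\overline M$. Multiply $\hat u$ by a smooth cutoff which vanishes near $Z$ and equals $1$ outside $\T'$. The result is the desired $u$.

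Let $\eta$ be the $1$-form on $M$ which equals $*du$ on each fiber and satisfies $\eta(X_1)=0$. Consider the closed forms
\[
\beta^\delta=\beta_1+\delta\,d\eta.
\]
They agree with $\beta_1$ near $Z$. Fix a compact set $N\subset M\setminus Z$ which contains $M\setminus\T$ and the support of $u$, and is so large that $D\geq c$ for $\beta_1$ on $M\setminus(N\cup Z)$. On the fibers, $\beta^\delta=(1+\delta\Delta_1u)\beta_1$. So for small $\delta$ the form $\beta^\delta$ is admissible, with fiber metric $(1+\delta\Delta_1u)h_1$. Its associated quantities $S_\delta$, $B_\delta$, $k_\delta$ depend smoothly on $\delta$. In particular $S_\delta>0$ on $N$ for small $\delta$, and on $N$ we can expand
\[
D_\delta=D_0+\delta D_1+O(\delta^2).
\]

Here $D_0\geq0$, and $D_0$ vanishes exactly on $M\setminus\T$. On that set $k_0=0$ and $B_0=0$, by \eqref{sol}. Hence $B_\delta=O(\delta)$ there. The formula for Gaussian curvature under a conformal change, together with \eqref{biharmonic}, gives
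\[
k_\delta=\frac{k_0+\frac12\Delta_1\log(1+\delta\Delta_1u)}{1+\delta\Delta_1u}=\frac\delta2+O(\delta^2)\qquad\text{on }M\setminus\T.
\]
By \eqref{D}, $D_1=1/2$ wherever $D_0=0$. Lemma \ref{compact} shows that $\inf_ND_\delta>0$ for small $\delta>0$. We fix such a $\delta$ and put $\beta_2=\beta^\delta$. It satisfies \eqref{strict}.

\medskip
\emph{The analytic form.} Now assume we are in the closed case. We use two standard facts about a closed real-analytic manifold. It carries a real-analytic Riemannian metric, and the first cohomology of the sheaf of real-analytic sections of any real-analytic vector bundle vanishes \cite{Car,Gra}. Fix such an auxiliary metric. Its Hodge Laplacian is elliptic with analytic coefficients, so a form is analytic wherever its Laplacian is \cite{MN}, and eigenforms are analytic.

Let $G$ be the Green operator. The Hodge decomposition of the closed form $\beta_2$ is
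\[
\beta_2=\beta_*+d\eta_0,\qquad\eta_0=d^*G\beta_2,
\]
where $\beta_*$ is harmonic and therefore analytic. Since $\beta_2$ is analytic in a neighborhood $\mathcal O$ of $Z$, so is $\eta_0$.

Let $\zeta$ be the square of the ratio of the flat area form on the fibers to the area form induced by the auxiliary metric. Near $Z$ it is $|z|^{2p-4}$ times a positive analytic function. Thus $\zeta$ is analytic on $M$, vanishes exactly on $Z$, and is $O(|z|^2)$ there. Fix an integer $L$ with $2L-3\geq2p$ for every component of $Z$.

The form $\zeta^{-L}\eta_0$ is analytic on $\mathcal O\setminus Z$. By the vanishing of cohomology, applied to the cover $\{M\setminus Z,\mathcal O\}$, it equals $\alpha_1-\alpha_2$ with $\alpha_1$ analytic on $M\setminus Z$ and $\alpha_2$ analytic on $\mathcal O$. The forms $\zeta^L\alpha_1$ and $\eta_0+\zeta^L\alpha_2$ agree on the overlap, so they define an analytic form $\eta_1$ on $M$. By construction,
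\[
\eta_0=\eta_1+\zeta^L\eta_2
\]
with $\eta_2$ smooth on $M$. Given $\kappa>0$, truncate the eigenform expansion of $\eta_2$ to obtain an analytic form $\eta_3$ with $\|\eta_3-\eta_2\|_{C^3}\leq\kappa$. Set
\[
\beta_3=\beta_*+d(\eta_1+\zeta^L\eta_3).
\]
This form is closed and analytic, and
\[
\beta_3-\beta_2=d\big(\zeta^L(\eta_3-\eta_2)\big).
\]
The $2$-jet of the difference is $O(\kappa)$ on $M$ and $O(\kappa|z|^{2p})$ near $Z$, with constants independent of $\kappa$. In particular, $\beta_3$ is admissible for small $\kappa$, and its $2$-jet along $Z$ is that of $\beta_1$.

We use subscripts $2$ and $3$ for the quantities attached to $\beta_2$ and $\beta_3$. The differences $S_3-S_2$, $B_3-B_2$ and $k_3-k_2$ obey the same bounds as the $2$-jet of $\beta_3-\beta_2$, and the fiber metrics differ by a factor $1+O(\kappa)$. We know that $S_2\geq c|z|^{2p-4}$ near $Z$, and that $S_2\geq c$ away from $Z$. Hence, uniformly on $M\setminus Z$,
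\[
(1-C\kappa)S_2\leq S_3\leq(1+C\kappa)S_2,\qquad\big|S_2^{-1/2}(B_3-B_2)\big|\leq C\kappa.
\]
Moreover, $|S_2^{-1/2}B_2|^2=k_2-D_2\leq k_2$ is bounded. It follows from \eqref{D} that $D_3=D_2+O(\kappa)$ uniformly on $M\setminus Z$. So $\beta_3$ satisfies \eqref{strict} when $\kappa$ is small. This proves the proposition, and with it Theorems \ref{main} and \ref{cusped}.
\end{proof}

\end{document}
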